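# The Hassett–Keel program for α > 5/9

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus g ≥ 4 and every α > 5/9, we prove that the log canonical model $\overline M_g(\alpha)$ is the good moduli space of an explicit open substack of the stack of curves with A-singularities. In arbitrary genus this was known only for α > 2/3 − ε. All the critical values above 5/9 predicted by Alper, Fedorchuk and Smyth occur. There are others, and as g grows they accumulate at 5/9.

## 1. Introduction

We work over ℂ. The Hassett–Keel program asks for modular interpretations of the varieties
$$\overline M_g(\alpha)=\operatorname{Proj}\bigoplus_{m\ge0} H^0\big(\overline{\mathcal M}_g,\lfloor m(K+\alpha\delta)\rfloor\big).$$

### Previous results

- Hassett and Hyeon [HH1, HH2] treated the critical values 9/11 and 7/10. Alper, Fedorchuk, Smyth and van der Wyck [AFSW] treated 2/3. Their range α > 2/3 − ε is the best known in arbitrary genus.
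- The program is complete for g ≤ 4; see [ADLW] and its references. A conjectural outline down to 5/9, where D-singularities are expected to enter, is given in [AFS, Table 3].
- Alper and Halpern-Leistner [AHL] asked whether the moduli stacks are Θ-semistable loci. Tasin and Viviani [TV] proved this for α > 9/11, and proved one inclusion for α > 2/3 − ε.
- Gori, Modin and Pernice [GMP1] studied isotrivial degenerations of curves with A-singularities. In [GMP2, GMP3] they construct proper good moduli spaces of curves with at worst $A_r$-singularities for r ≤ 5. Their space for r = 5 is not projective.

### Results

Fix g ≥ 4. Let $\mathcal A$ be the stack of connected reduced projective curves of arithmetic genus g with ω ample and with only singularities $A_n: y^2=x^{n+1}$. This is the stack $\mathcal M_g^{2g+1}$ of [GMP1]. We say that a smooth point has type $A_0$.

On $\mathcal A$ we have the Hodge class λ and the Deligne pairing $\kappa=\langle\omega,\omega\rangle$. Put
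$$c=\frac{11-12\alpha}{2-\alpha},\qquad \Lambda_c=\kappa-c\lambda .$$
Then $K+\alpha\delta=(2-\alpha)\Lambda_c$, and 5/9 < α < 11/12 corresponds to 0 < c < 3. (For 11/12 ≤ α ≤ 1 the model is $\overline M_g$.) Define
$$w_{2k}=k^2c-(2k-1)^2,\qquad w_{2k+1}=\tfrac{k(k+1)}2\,c-2k^2 .$$
Thus $w_0,\dots,w_7$ equal $-1,\ 0,\ c-1,\ c-2,\ 4c-9,\ 3c-8,\ 9c-25,\ 6c-18$.

Let $X\in\mathcal A$, and let $p\in X$ have type $A_n$. A *dangling line* at p is a connected component of $X\setminus\{p\}$ isomorphic to $\mathbb A^1$. Set
$$w(p)=w_n+\#\{\text{dangling lines at }p\}.$$
A *patch of type* n ≥ 2 is an open subscheme $H\subset X$ isomorphic to an affine curve $y^2=f(x)$ with $\deg f=n+1$. It may be singular or reducible. Write $\partial H=\overline H\setminus H$.

A *degeneration* of X is a $\mathbb G_m$-equivariant family in $\mathcal A$ over $\mathbb A^1$ with fibre X over 1. Its *weight* μ is the order at 0 of an invariant rational section of $\Lambda_c$.

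**Theorem A.** *Let g ≥ 4 and let α ∈ (5/9, 11/12) be rational. For $X\in\mathcal A$ the following are equivalent.*

*(a) X satisfies:*

- *(S1) $w(p)\ge0$ for every singular point p;*
- *(S2) for all pairwise disjoint patches $H_1,\dots,H_m$ (m ≥ 1) of types $n_1,\dots,n_m$,*
$$\sum_{p\in\partial H_1\cup\dots\cup\partial H_m}w(p)\ \ge\ \sum_i w_{n_i}.$$

*(b) Every degeneration of X has weight μ ≥ 0.*

*(c) Some section of a positive multiple of $\Lambda_c$ on $\mathcal A$ is nonzero at X.*

*These curves form an open substack $\overline{\mathcal M}_g(\alpha)\subset\mathcal A$ containing $\mathcal M_g$. It has a projective good moduli space, to which $K+\alpha\delta$ descends as an ample class. This space is $\overline M_g(\alpha)$.*

For c < 3 and k ≥ 4 we have $w_{2k}+1<0$ and $w_{2k+1}+2<0$. So (S1) allows only $A_1,\dots,A_7$.

Only finitely many linear inequalities in c occur in (S1) and (S2). Hence the stack is locally constant in α away from finitely many *critical values*. At each of these there are open immersions
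$$\overline{\mathcal M}_g(\alpha+\varepsilon)\subset\overline{\mathcal M}_g(\alpha)\supset\overline{\mathcal M}_g(\alpha-\varepsilon).$$

**Theorem B.** *Let g ≥ 7.*

1. *The critical values in (17/28, 2/3) are exactly 19/29 and 12/19 if g is even. They are exactly 45/68, 19/29, 31/48 and 12/19 if g is odd.*
2. *The values 17/28, 49/83, 32/55 and 42/73 are critical.*
3. *The value (10m+7)/(18m+10) is critical whenever m ≥ 1 and g ≥ 3m+3.*

*At each of these values, $\overline M_g(\alpha+\varepsilon)\to\overline M_g(\alpha)$ is not an isomorphism.*

The values 45/68, 31/48, and those in (3) with m ≥ 2, are absent from [AFS, Table 3]. We make no claim for α ≤ 5/9 or for pointed curves.

### Method

We treat all values of α at once. For a curve over ℂ((t)), we define a convex function on lattices of 1-forms and show that its minimizers are models with A-singularities (§§2–3). The function comes from a GIT problem relative to $\overline M_g$, and this yields the moduli space (§4).

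Several ideas are borrowed. Semistable reduction as height minimization appears in [Z]. The use of Clifford's inequality comes from the classical GIT of curves [M, HH2]. The use of Harder–Narasimhan filtrations follows Xiao's proof of the slope inequality. The numbers $w_n$ are the characters computed in [AFS], and the analysis of degenerations in §5 is modelled on [GMP1].

### Standard facts

**(F1)** The stack $\mathcal A$ is smooth, irreducible and of finite type. It equals $[I/GL_r]$, where I is the quasi-projective scheme of curves with a basis of $H^0(\omega^m)$, for a fixed m ≫ 0. The group $\operatorname{Aut}^\circ X$ is a torus unless X has an $A_{2g+1}$ point. See [GMP1, §§3.1, 4.2].

**(F2)** Non-nodal curves have codimension at least 2 in $\mathcal A$. So sections of $m\Lambda_c$ on $\overline{\mathcal M}_g$ extend to $\mathcal A$. The ring of these sections is finitely generated by [BCHM, Cor. 1.1.2], since $K+\alpha\delta$ comes from a klt pair on $\overline M_g$ [HH1].

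**(F3)** The class κ is ample on $\overline M_g$, and ω is nef on the universal stable curve (Arakelov, Mumford). On $\mathcal A$ we have $\det\pi_*\omega^m=\lambda+\binom m2\kappa$.

**(F4)** A finite type stack with affine diagonal has a separated good moduli space if and only if it is Θ-complete and S-complete [AHH, Thm. A].

**(F5)** In such a stack, a specialization from a ℂ-point to a ℂ-point with reductive stabilizer is realized by a map from $[\mathbb A^1/\mathbb G_m]$. This is the Hilbert–Mumford theorem applied in the étale chart of [AHR].

## 2. A convex function on lattices

Let R = ℂ[[t]], and let $\mathcal C$ be a stable curve over R with smooth generic fibre C. We freely replace t by a root, normalizing lengths and intersection numbers so that they are unchanged. A *lattice* is a lattice in $H^0(C,\omega)$ after such an extension. An *A-model* is a model of C with special fibre in $\mathcal A$. Throughout, c ∈ (0,3) is rational.

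Let deg N be the virtual length of $N/H^0(\omega_{\mathcal C})$. Consider a regular semistable model $\mathcal Y\to\mathcal C$ and a nef line bundle $L=\omega_{\mathcal C}(U)$ on it, with U vertical. Put
$$E(L)=U\cdot(L+\omega_{\mathcal C}).$$
This is the virtual length of $\langle L,L\rangle/\langle\omega_{\mathcal C},\omega_{\mathcal C}\rangle$.

The function E is strictly increasing. Indeed, if $L'=L(D)$ is nef and D ≥ 0, then $E(L')-E(L)=D\cdot(L+L')\ge0$. Equality forces $D\cdot L=D^2=0$, so D = 0.

For a lattice N, choose $\mathcal Y$ so that the sheaf
$$L_N=\omega_{\mathcal C}+N\cdot\mathcal O_{\mathcal Y}$$
is invertible. For m ≥ 2, the power $L_N^m$ is generated by $H^0(\omega_{\mathcal C}^m)$ and $N^m$. So $L_N$ descends to an ample line bundle on
$$\mathcal X_N=\operatorname{Proj}\bigoplus_m H^0(L_N^m),$$
which is a normal model with reduced special fibre. For a lattice N and an A-model $\mathcal X$, define
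$$F_c(N)=E(L_N)-c\deg N,\qquad h_c(\mathcal X)=E(\omega_{\mathcal X})-c\deg H^0(\omega_{\mathcal X}).$$
For s in the fibre of $m\Lambda_c$ at C,
$$\operatorname{ord}_{\mathcal X}s=\operatorname{ord}_{\mathcal C}s+m\,h_c(\mathcal X).\tag{2.1}$$

**Lemma 2.1.** *Let $\mathcal X$ be an A-model and $N=H^0(\omega_{\mathcal X})$. Then $L_N\subset\omega_{\mathcal X}$ and $F_c(N)\le h_c(\mathcal X)$. If equality holds, then $\mathcal X=\mathcal X_N$.*

*Proof.* Let $\mathcal Y$ dominate $\mathcal X$. Since $\omega_{\mathcal C}\subset\omega_{\mathcal Y}$ and $\mathcal X$ is normal, $H^0(\omega_{\mathcal C}^m)\subset H^0(\omega_{\mathcal X}^m)$. Hence $L_N\subset\omega_{\mathcal X}$ on $\mathcal Y$. Now use that E is strictly increasing. ∎

### The graph of a model

We may assume that the components of $\mathcal Y_0$ are smooth. When working on a fixed $\mathcal Y$, we rescale so that t is a uniformizer.

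The model $\mathcal Y$ arises from the minimal resolution of $\mathcal C$ by blowing up smooth points of special fibres. Call the components of the minimal resolution *core* components and the others *outer*. The outer components form trees rooted in the core.

Let d(Z) be the distance from a component Z to the core. Then $\omega_{\mathcal Y}=\omega_{\mathcal C}(\sum d(Z)Z)$.

Let $L=\omega_{\mathcal C}(U)$ be either $L_N$ or the dualizing sheaf of an A-model, and write $U=\sum u(Z)Z\ge0$. Let X be the special fibre of the model defined by L. A component *survives* if it is not contracted in X.

For an outer component Z, the degree of L on the union of Z and its descendants is
$$b(Z)=u(\text{parent of }Z)-u(Z)\ \ge0.\tag{2.2}$$

A point ξ of a surviving component Z is a branch of X. Let ρ(ξ) be the order at ξ of the restriction to Z of the canonical section $s_0$ of $\mathcal O(U)$. It is ∞ if u(Z) > 0.

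The support of U is the common zero locus of $H^0(\omega_{\mathcal C}^2)\subset H^0(L^2)$. So it is the preimage of a closed set Σ ⊂ X. If $L=L_N$, then N generates L along Σ.

### Chow weights

Let $s_1,\dots,s_g$ be a basis of N. For rational numbers $r_i$ and τ, put $N_\tau=\langle t^{\tau r_i}s_i\rangle$. Any two lattices are joined by such a path. Set $r_0=0$.

For a surviving component Z, let $r_Z$ be the least $r_i$, 0 ≤ i ≤ g, with $s_i|_Z\ne0$. For ξ ∈ Z, let $\varphi_\xi$ be the largest convex nonincreasing function on [0,∞) with $\varphi_\xi(\operatorname{ord}_\xi s_i)\le r_i$ for all i with $s_i|_Z\neq0$.

**Lemma 2.2.**

1. *The function $\tau\mapsto F_c(N_\tau)$ is convex and piecewise linear.*
2. *If all $r_i\ge0$, its right derivative at 0 is $c\sum r_i-e$, where*
$$e=\sum_Z\Big(2r_Z\deg L|_Z+\sum_{\xi\in Z}2\int_0^\infty(\varphi_\xi-r_Z)\Big).$$
3. *$F_c$ attains its minimum on the set of sublattices of N.*

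*Proof.* The model $\mathcal X_N$ maps finitely to
$$J=\operatorname{Proj}\Big(\bigoplus_m H^0(\omega_{\mathcal C}^m)\otimes\operatorname{Sym}N\Big),$$
and $L_N$ is the pullback of $\mathcal O(1)$. Embed J by some $\mathcal O(m)$, and let v be a primitive Chow form of the image cycle. The Chow line is the Deligne pairing [Z, §1]. Hence
$$m^2\big(E(L_{\gamma N})-E(L_N)\big)=-\operatorname{val}(\gamma^{-1}v)$$
for every invertible matrix γ. Here val denotes the least valuation of a coordinate. This gives (1).

It also shows that the derivative of E at 0 is minus the normalized Chow weight of the special cycle. By [M, Thm. 2.9 and its proof], that weight is the multiplicity of the ideal $(t^{r_i}s_i)_{i\ge0}$, summed over the surfaces $Z\times\mathbb A^1$. The common factor $t^{r_Z}$ contributes $2r_Z\deg L|_Z$. The remaining ideal is locally monomial, and its multiplicity is twice the area under its Newton polygon. This gives (2).

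For (3), we have E ≥ 0 and c > 0, so only sublattices of bounded colength matter. These are the lattices γN with γ in an affinoid. The coordinates $f_j$ of $\gamma^{-1}v$ have no common zero on it. Apply the maximum modulus principle to $1/f_j$ on each rational domain $\{|f_i|\le|f_j|\text{ for all }i\}$. It follows that $\max_j|f_j|$ attains its minimum over a finite extension. ∎

Call N *semiminimal* if it minimizes $F_c$ among its own sublattices.

## 3. Minimizers are A-models

**Theorem 3.1.** *If N is semiminimal, then $\mathcal X_N$ is an A-model, $L_N$ is its dualizing sheaf, and some core component survives.*

*Proof.* Write $\mathcal X=\mathcal X_N$, $L=L_N$ and f = u − d. Then $L=\omega_{\mathcal Y}(\sum f(Z)Z)$.

Let $W\subsetneq N/tN$ be a subspace. Apply Lemma 2.2(2) with weight 0 on W and weight 1 on a complement. This gives
$$2\sum_{Z}\deg L|_Z+\sum_\xi\min\big(\rho(\xi),\operatorname{ord}_\xi W\big)\ <\ 3\operatorname{codim}W.\tag{3.1}$$
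The first sum is over the components of X contained in Σ on which W vanishes. The second is over the branches on all other components.

Taking for W the sections that vanish at a point p ∈ Σ, we get
$$\sum_{\xi\text{ at }p}\min\big(\rho(\xi),\operatorname{mult}\xi\big)\le2.\tag{3.2}$$
In particular p has at most two branches.

**Step 1: f ≤ 0 on surviving components.**

Suppose that the maximum $f_0$ of f on these components is positive. Let Z ⊂ X be a connected component of the union of those with $f=f_0$. Then Z ⊂ Σ, so N generates $L|_Z$. The inclusion $t^{f_0}L\subset\omega_{\mathcal X}$ restricts to an injection $\sigma:L|_Z\to\omega_Z$.

Let $a=\deg L|_Z$, and let h be the dimension of the image of N in $H^0(L|_Z)$. Then h ≥ 2, since L is ample.

Clifford's inequality a ≥ 2h − 2 holds here. To see this, choose a section s of $L|_Z$ vanishing only at smooth points where σ is invertible. Inside $H^0(\omega_Z)$, the subspaces $\sigma H^0(L|_Z)$ and $sH^0(\omega_Z\otimes L^{-1})$ meet in ℂσs. So their dimensions add up to at most $p_a(Z)+1$, and Riemann–Roch gives the inequality.

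Let W be the space of sections vanishing on Z. If Z = X, then (3.1) gives 4g − 4 < 3g, which is false for g ≥ 4.

Otherwise some other component meets Z at a point p, and it contributes at least 1 to (3.1). So 4h − 3 ≤ 2a + 1 < 3h, which forces h = a = 2. Now apply (3.1) to the hyperplane of sections vanishing at p. The curve Z contributes 2 and the other component contributes at least 1. This is a contradiction.

In particular, u = 0 on every surviving core component.

**Step 2: the first surviving component of a tree.**

Let Z be a surviving outer component with no surviving outer ancestor. Let ξ be the point where Z meets its parent, and let p be the image of ξ in X. Then ρ(ξ) ≥ b(Z) > 0, so p ∈ Σ.

By (2.2), the root of the tree has u > 0, so it is contracted. Hence the fibre $\mathcal Y_p$ over p contains a core component. Let γ be the arithmetic genus of $\mathcal Y_p$. Comparing genera before and after its contraction gives
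$$\delta(p)=\gamma+\#\{\text{branches at }p\}-1.$$
Since the core is connected, exactly one of the following holds. The equalities come from counting the degree of L.

- **(i)** Some core component survives. Then p has a second branch η, which lies on a core component at a node of the core, and $b(Z)+\rho(\eta)=2\gamma-1$.
- **(ii)** No core component survives, and p has a second branch on an outer component Z′. Then γ = g and $b(Z)+b(Z')=2g-2$.
- **(iii)** No core component survives, and p is unibranch. Then γ = g and $b(Z)=2g-2$.

*In cases (i) and (ii), both branches are smooth.* Suppose one is singular. By (3.2) it has ρ = 1. The equalities then show that δ(p) ≥ 3 and that the other branch has ρ ≥ 2. By (3.2) the other branch is smooth.

For m = 2, 3, divide a general section of $\omega_{\mathcal C}^m$ by a local generator of $L^m$. We obtain two functions of orders 2 and 3 on the singular branch, both of order at least 2 on the smooth branch. So the singular branch is an ordinary cusp, and these functions generate its maximal ideal.

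They therefore generate the maximal ideal of the scheme-theoretic intersection of the two branches. Viewed on the smooth branch, they lie in the square of that ideal. So the intersection is reduced and δ(p) = 2, a contradiction.

*In cases (i) and (ii), f takes the same value on both branches.* Let s generate L at p. Let $Z_1$ be the component carrying one of the branches, and let $Z_1'$ be the adjacent component of $\mathcal Y_p$. The form $t^{f(Z_1)}s$ restricts to a differential on $Z_1$ with a pole of order $1+f(Z_1')-f(Z_1)$. This order is $b(Z_1)+2$ if $Z_1$ is outer, and ρ(η) + 1 for the branch η.

If f were smaller on the other branch, this form would be a local section of $\omega_X$ vanishing on that branch. It would then be regular on the smooth branch $Z_1$, contradicting the pole just found.

Thus $t^{f(Z)}s$ generates $\omega_X$ at p. If ι is the intersection number of the two branches, both pole orders equal ι:
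$$\iota=b(Z)+2,\qquad\text{and in case (i)}\quad\iota=\rho(\eta)+1.\tag{3.3}$$

*Cases (ii) and (iii) do not occur.* In case (ii), p has type $A_{2g+1}$, and ρ ≥ g − 1 on both branches by (3.3). In case (iii), ρ ≥ 2g − 2, so p has type $A_{2g}$ by (3.2).

In either case, use local coordinates with $y^2=x^{n+1}$. On each branch, both ρ and ord y are at least 3 ord x. The sections lying in $(x^j,y)L$ form a subspace of N/tN of codimension at most j. Take a basis adapted to this flag, with weights 3, 2, 1, 0 for j = 0, 1, 2, 3.

Then $\sum r_i\le6$, and $\varphi_\xi(a)\ge3-a/\operatorname{ord}_\xi x$ on each branch at p. The orders of x on these branches add up to 2. Hence e ≥ 18 > 6c, contradicting semiminimality.

So we are always in case (i). It follows that a core component survives, that f(Z) = 0, and that u(Z) = d(Z) > 0.

**Step 3: no descendant of Z survives.**

Otherwise $a=\deg L|_Z\le b(Z)-1=\iota-3$. The sections vanishing on Z form a subspace W of codimension at most a + 1. They vanish to order at least ι on η.

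In (3.1), the component Z contributes 2a and the branch η contributes ι − 1. A surviving descendant meeting Z in X contributes at least 1. The total is at least 3(a+1), a contradiction.

Hence f = 0 on all surviving components. Since $\mathcal X$ is normal, $L=\omega_{\mathcal X}$. So X is Gorenstein with ample dualizing sheaf.

**Step 4: all singular points are double points.**

Let $c_\xi$ be the pole order at ξ of a generator of $\omega_X$. Then $c_\xi\le\rho(\xi)+1$, and the $c_\xi$ at a point p add up to 2δ(p).

If p ∉ Σ, then all $c_\xi\le1$, so p is smooth or a node.

Suppose p ∈ Σ is unibranch. By (3.2), either its multiplicity is at most 2, or ρ ≤ 2. In the second case δ ≤ 1, so again the multiplicity is at most 2.

Suppose p ∈ Σ has two branches. The dualizing module of one branch consists of non-generators of $\omega_{X,p}$. If that branch is singular, the module contains a form with a pole of order at least 2. Then $c_\xi\ge3$, so ρ(ξ) ≥ 2, contradicting (3.2). So both branches are smooth.

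Reduced curve singularities of multiplicity 2 are of type A. ∎

**Corollary 3.2.** *If $F_c$ has a minimum, then $\min h_c=\min F_c$. The map $\mathcal X\mapsto H^0(\omega_{\mathcal X})$ is then a bijection from the minimizers of $h_c$ to those of $F_c$, with inverse $N\mapsto\mathcal X_N$.*

*Proof.* A minimizer N equals $H^0(L_N)$, because this larger lattice defines the same line bundle and c > 0. Now apply Theorem 3.1 and Lemma 2.1. ∎

**Corollary 3.3.** *If $\mathcal C$ is smooth over R, then $F_c\ge0$.*

*Proof.* By Lemma 2.2(3), it suffices to consider semiminimal N. The only core component survives, so it has u = 0. Hence $N\subset H^0(\omega_{\mathcal C})$ and $F_c(N)\ge0$. ∎

## 4. The moduli space

Let $\mathcal A(c)\subset\mathcal A$ be the open substack defined by condition (c) of Theorem A. We prove that its good moduli space is $\overline M_g(\alpha)$.

### 4.1 An auxiliary quotient

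Choose a finite surjection $B\to\overline{\mathcal M}_g$ with B a normal projective variety, Galois over $\overline M_g$ with group Γ. Let $\pi:\mathcal C\to B$ be the stable curve, and let B° be the locus of smooth fibres. Let θ be the pullback of κ to B; it is ample.

Put $V=\mathbb C^g$, G = GL(V), $\mathcal R=\bigoplus\pi_*\omega^m$ and
$$J=\operatorname{Proj}_B(\mathcal R\otimes\operatorname{Sym}V).$$
The line bundle $\mathcal O_J(1)$ is relatively ample. It is nef by (F3), since $\mathbb P_{\mathcal C}(\omega\oplus V)$ surjects onto J. So $\mathcal O_J(1)+\varepsilon\theta$ is ample for every ε > 0.

Let Y° → B° be the G-torsor of isomorphisms $V\to H^0(\mathcal C_b,\omega)$. Each point of Y° embeds $\mathcal C_b$ in J, and is determined by the image. Let Y ⊃ Y° be the normalization of the closure of Y° in B × Chow(J). The groups G and Γ act on Y, and the actions commute.

The Chow polarization for $\mathcal O_J(1)+\varepsilon\theta$ has the form $\Lambda+(4g-4)\varepsilon\theta$. Here Λ is the linearized ℚ-line bundle given by the Deligne pairing $\langle\mathcal O(1),\mathcal O(1)\rangle$. Put
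$$\Lambda^Y_c=\Lambda-c\det V.$$
Then $\Lambda_c^Y+\varepsilon\theta$ is ample for all ε > 0. Its semistable locus $Y^{ss}$ is independent of ε, by the Hilbert–Mumford criterion, since G acts trivially on (B, θ). Therefore $\Lambda^Y_c$ descends to a **nef** class P on $Q=Y^{ss}/\!/G$.

An *arc* will mean a ℂ[[t]]-point whose generic point lies over B°. On the normal spaces below, regularity of a rational section can be tested on general arcs. So can the valuative criteria, allowing roots of t.

Fix an arc of B. Its lifts to [Y/G] with generic point in [Y°/G] = B° correspond to lattices N. On the lift given by N, an element s of the generic fibre of $m\Lambda_c$ has order
$$\operatorname{ord}_{\mathcal C}s+mF_c(N)\tag{4.1}$$
as a section of $m\Lambda_c^Y$.

Corollary 3.3, applied to constant arcs, and the Hilbert–Mumford criterion give $Y^\circ\subset Y^{ss}$. In particular Q → B is birational.

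By semistable reduction in GIT [M, Lemma 5.3], every arc of B has a lift to $[Y^{ss}/G]$, after taking a root of t. Some invariant section is a unit on this lift, and it is regular on every other lift. So (4.1) gives:

**(4.2)** *$F_c$ has a minimum, and the minimizers are exactly the lifts to $[Y^{ss}/G]$.*

### 4.2 Semiampleness

**Proposition 4.1.** *An A-model minimizes $h_c$ if and only if its special fibre lies in $\mathcal A(c)$. In particular $\mathcal M_g\subset\mathcal A(c)$.*

*Proof.* Apply (4.1) with $N=H^0(\omega_{\mathcal C})$. It shows that invariant sections of $m(\Lambda_c^Y+\varepsilon\theta)$ give regular sections of $m(\Lambda_c+\varepsilon\kappa)$ on B. Nonzero ones exist for every c ∈ (0,3) and ε > 0. Since κ is ample, each $\Lambda_c$ is big on $\overline M_g$.

By (4.1) and (4.2), a rational section s of $m\Lambda_c$, viewed as a section of mP, has order
$$\operatorname{ord}_Qs=\operatorname{ord}_{\mathcal C}s+m\min F_c$$
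along the corresponding arc of Q.

Suppose s is regular on $\overline{\mathcal M}_g$. Then it is regular on $\mathcal A$ by (F2), so $\operatorname{ord}_Qs\ge0$ by Corollary 3.2 and (2.1). Conversely, $\operatorname{ord}_Qs\ge0$ implies $\operatorname{ord}_{\mathcal C}s\ge0$, because $\min F_c\le0$. So for sufficiently divisible m,
$$H^0(Q/\Gamma,mP)=H^0(\overline{\mathcal M}_g,m\Lambda_c).$$
Thus P is nef and big on Q/Γ, and its section ring is finitely generated. Hence P is semiample [L, Thm. 2.3.15].

For any A-model $\mathcal X$,
$$\operatorname{ord}_{\mathcal X}s=\operatorname{ord}_Qs+m\big(h_c(\mathcal X)-\min F_c\big).$$
Some regular section has $\operatorname{ord}_Qs=0$, and the first claim follows. The second follows from Corollary 3.3. ∎

### 4.3 A rigidity lemma

**Lemma 4.2.** *Let $\pi:\mathcal X\to T$ be a family in $\mathcal A$ over a smooth connected projective curve. Suppose that $\omega_{\mathcal X/T}$ is nef and that deg κ = deg λ = 0. Then all fibres are isomorphic. If $\pi_*\omega$ is trivialized, the isomorphisms can be chosen to respect the trivialization.*

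*Proof.* The bundles $\mathcal E_m=\pi_*\omega^m$ have degree 0 by (F3). We claim that they are semistable.

If not, then after a finite base change some $\mathcal E_m$ contains a line bundle $\mathcal N$ of positive degree. So $m\omega-\pi^*\mathcal N$ is effective on some component S of $\mathcal X$. Since ω is nef and ω² = 0, we have $\omega^2\cdot S=0$. Then $\omega\cdot(m\omega-\pi^*\mathcal N)\cdot S<0$, contradicting nefness.

Semistable bundles of degree 0 on T form a Tannakian category, and $\bigoplus\mathcal E_m$ is a finitely generated graded algebra in it. On the subcategory it generates, the fibre functors at any two points of T are isomorphic as tensor functors. This identifies the canonical rings of the two fibres, compatibly with any morphism $\mathcal O_T^g\to\mathcal E_1$. ∎

### 4.4 Existence

The Hodge bundle defines a map $\mathcal A\to BG$. Let $\mathcal Z$ be the normalization of the closure of B° in $\mathcal A(c)\times_{BG}[Y/G]$. The projection $\mathcal Z\to\mathcal A(c)$ is representable, proper and surjective.

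Arcs of $\mathcal Z$ with generic point in B° are arcs of B together with a minimizing A-model. By Corollary 3.2 and (4.2), they correspond bijectively to arcs of $[Y^{ss}/G]$ with generic point in B°. So the second projection is a morphism
$$q:\mathcal Z\to[Y^{ss}/G]$$
that satisfies both valuative criteria on these arcs. Since B° is dense in $\mathcal Z$, the morphism q is proper. Its diagonal is affine, hence finite.

The pluricanonical forms in $\mathcal R$ are regular on the universal curve over $\mathcal Z$, because they are regular along all arcs. Together with V they have no base point, by Theorem 3.1. So the universal curve maps to [J/G], with ω the pullback of $\mathcal O(1)$. The fibre over z maps onto the support of the cycle q(z).

Consider a complete curve in a fibre of q. Over it, the Hodge bundle is trivialized and ω is pulled back from a fixed curve in J. By Lemma 4.2, the framed curves it parametrizes are all isomorphic. Hence q is quasi-finite.

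Thus q is proper, quasi-finite and birational, with normal target. In characteristic 0 this implies that $q_*$ is exact and $q_*\mathcal O=\mathcal O$. So $\mathcal Z\to Q$ is a good moduli space. By (F4), $\mathcal Z$ is Θ-complete and S-complete.

We transfer these properties to $\mathcal A(c)$. For a discrete valuation ring O, let S be $\Theta_O$ or $\overline{ST}_O$. Take a family in $\mathcal A(c)$ over the complement $j:S\setminus0\to S$ of the closed point.

After an extension of O, giving a faithfully flat map S′ → S, the generic point lifts to $\mathcal Z$. The lift extends over $S'\setminus0$ by properness, since that stack is regular and its points have codimension at most 1. It then extends over S′.

The graded algebra $\bigoplus j_*\pi_*\omega^m$ commutes with flat base change. Over S′ it becomes the canonical algebra of the extended family. By descent, its Proj is a family in $\mathcal A(c)$ over S. The extension is unique because the diagonal is affine.

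By (F4), $\mathcal A(c)$ has a separated good moduli space M. It is proper, because Q → M is surjective.

### 4.5 Projectivity

Sections of multiples of $\Lambda_c$ define a morphism $M\to\overline M_g(\alpha)$. It is birational because $\Lambda_c$ is big, and its target is normal. It remains to show that it contracts no curve.

Suppose it contracts a curve. Lift this curve to a map T → Q, with T a smooth projective curve. Then P·T = 0. After a finite cover, semistable reduction at finitely many points lifts the map to $T\to[Y^{ss}/G]$. Let $\mathcal V$ be the associated bundle of rank g.

*We may choose the lift so that $\mathcal V$ is semistable of degree 0.* After a further cover, the Harder–Narasimhan slopes of $\mathcal V$ are integers. They define a cocharacter γ of G.

Use $m(\Lambda_c^Y+\varepsilon\theta)$ to embed Y equivariantly in the space of lines of a representation W. The lift gives a line subbundle $\ell\subset W(\mathcal V)$ of degree $-m\varepsilon\,\theta\cdot T$. In characteristic 0, the filtration of $W(\mathcal V)$ by γ-weights has semistable graded pieces, with slopes equal to the weights.

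Let ν be the largest number with $\ell\subset W(\mathcal V)^{\ge\nu}$. Then deg ℓ ≤ ν. GIT semistability of the generic point gives ν ≤ 0. The ratio ν/m is a Hilbert–Mumford weight of $\Lambda_c^Y$, so it is independent of ε. Letting ε → 0 gives ν = 0.

Project ℓ to the graded piece of weight 0. Fibrewise, this takes the limit under γ, so it preserves the values of all invariants. We obtain another lift of T → Q to $[Y^{ss}/G]$, whose bundle is $\operatorname{gr}\mathcal V$.

Finally, fix a point o ∈ T and twist the summand of slope σ by $\mathcal O(-\sigma o)$. This does not change the weight 0 part of the associated bundle. It therefore gives the required lift.

After a finite cover, lift this map to $\mathcal Z$. We obtain a family in $\mathcal A(c)$ with deg λ = 0 and $\deg\Lambda_c=0$. Its dualizing sheaf is pulled back from $\mathcal O(1)$ on $\operatorname{Proj}_T(\mathcal R\otimes\operatorname{Sym}\mathcal V)$. That bundle is nef, because $\omega_{\mathcal C}\oplus\mathcal V$ is nef. By Lemma 4.2 the map T → M is constant, a contradiction.

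Hence $M\cong\overline M_g(\alpha)$.

## 5. The stability conditions

We finish the proof of Theorem A by showing that (a), (b) and (c) are equivalent. The implication (c) ⇒ (b) is immediate.

### 5.1 The weight of a degeneration

Let p have type $A_{2k}$ or $A_{2k+1}$. Let $\Pi_p$ be the quotient of $\omega_{X,p}$ by the forms with at most simple poles on the branches. It has the basis $x^j\,dx/y$ for 0 ≤ j < k. The seminormalization $X^{sn}$ is nodal and connected, so there is an exact sequence
$$0\to H^0(\omega_{X^{sn}})\to H^0(\omega_X)\to\bigoplus_p\Pi_p\to0.\tag{5.1}$$

Consider a degeneration with central fibre X′. Grade functions so that the coordinate t on the base has degree 1. Let p be an isolated fixed point of X′ other than a node, of type $A_{n(p)}$. The local coordinates on its branches have a common degree $a_p\ne0$. We claim that
$$\mu=-\sum_pa_p\,w_{n(p)}.\tag{5.2}$$

The action on the first term of (5.1) is trivial. So p contributes $k^2a_p$ to the weight of λ if n(p) = 2k, and $\frac{k(k+1)}2a_p$ if n(p) = 2k+1.

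For κ, take a component with nontrivial action and a coordinate z of degree a on its normalization. Let $c_0,c_\infty$ be the pole orders of ω at the two fixed points. The sections of $\omega^m$ there are $z^j(dz/z)^m$, for $-m(c_0-1)\le j\le m(c_\infty-1)$. The leading term of their total degree shows that the component contributes $a(c_0-1)^2-a(c_\infty-1)^2$ to κ. Summing gives (5.2).

### 5.2 Proof of (b) ⇒ (a)

For (S1), take S = {p} and no patches. For (S2), take the given patches and $S=\bigcup\partial H_i$. In both cases, add the dangling lines at points of S as "patches of type 0", with equation y² = x.

Let $\widetilde X$ be the partial normalization of X at S. Blow up $\widetilde X\times\mathbb A^1$ at the points (ξ, 0), for all branches ξ over S.

Choose coordinates z on these branches so that the singularities at S are given by $(x,y)=(z^2,z^{2k+1})$ or $(z,\pm z^{k+1})$. Recreate the singularities along the strict transforms of the sections, by the same formulas in the coordinates z/t. Over t ≠ 0 this recovers X. Each point of S gives a fixed point of the same type with $a_p=-1$.

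Next contract the closure of each patch $y^2=f(x)$ in the central fibre. Let i and j be the pole orders of x and y at infinity. The contraction is given by $x'=t^ix$ and $y'=t^jy$, and its image is the surface
$$y'^2=t^{2j}f(t^{-i}x').$$
So a patch of type n gives a fixed point of type $A_n$ with $a_p=1$.

On the resulting central fibre, ω is nef. Indeed, a component of $\widetilde X$ could acquire negative degree only if it came from a dangling line, and those were contracted. On each new component the two pole orders add up to at least 2.

Pass to the relative canonical model. This contracts chains of rational bridges to nodes and tacnodally attached rational tails to cusps. It does not change κ or λ. We obtain a degeneration, and by (5.2) its weight is
$$\sum_{p\in S}w(p)-\sum_iw_{n_i},$$
where the second sum is over the original patches. This proves (S1) and (S2).

### 5.3 Proof of (a) ⇒ (b)

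Take any degeneration of X. Near a fixed point p as in §5.1, the total space has a homogeneous equation
$$y^2=x^{n+1}+\sum_{i<n}\beta_i(t)x^i.$$

If $a_p<0$, homogeneity forces all $\beta_i=0$. So p is the limit of a point $\hat p\in X$ of the same type.

If $a_p>0$, all coordinates have positive degree. The points flowing to p then form an affine open set with this equation. Its fibre over t = 1 is a patch $H_p$ of type n, or $\mathbb A^1$ if n = 0. Different points p give disjoint sets $H_p$.

We need three observations.

*First, each point of $\partial H_p$ is a node or a point $\hat q$ with $|a_q|\ge a_p$.*

Start at a branch of p and follow its component to the other fixed point. The local coordinate z there has degree $-a_p$. If this point is a node that is smoothed in the family, its equation is $zz'=t^m$. Then z′ has degree greater than $a_p$, and we continue along the next component.

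The degrees increase, so the walk stops. It stops at a node that is not smoothed, or at a point q with $a_q\le-a_p$. Either way it determines a branch of X, at a node or at $\hat q$.

The local equations show that nearby points of this branch flow along the chain just traversed. They therefore enter the open set attracted to p. So this is a branch at infinity of $H_p$. Different branches at p give different chains, so we obtain all branches at infinity.

*Second, if q is smooth and $a_q<0$, then $\hat q\in\partial H_p$ for a singular p with $a_p=|a_q|$.* Indeed, by ampleness of ω, the other fixed point on its component is singular and not a node.

*Third, each dangling line at $\hat q$ gives its own smooth fixed point p with $a_p=|a_q|$.* After normalizing along the section through $\hat q$, the line specializes to a tree of rational curves. By ampleness this tree is irreducible, and p is its second fixed point.

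Since $w_0=-1$, the third observation and (5.2) give
$$\mu\ \ge\ \int_0^\infty\Big(\sum_{a_q<-s}w(\hat q)-\sum_{a_p>s,\ n(p)\ge2}w_{n(p)}\Big)\,ds .$$
By the first observation, the first sum includes every non-nodal boundary point of the patches in the second sum. Nodes have w = 0. By the second observation, the remaining points of the first sum are singular. So the integrand is nonnegative by (S1) and (S2), and μ ≥ 0.

The same argument gives:

**(5.3)** *If (S2) is always strict, and (S1) is strict at non-nodal points, then μ > 0 for every nontrivial degeneration.*

### 5.4 Condition (S1) implies semiminimality

**Lemma 5.1.** *In an A-model with special fibre X, the surviving outer components are exactly the closures of the dangling lines. If X satisfies (S1), then $N=H^0(\omega_{\mathcal X})$ is semiminimal and $L_N=\omega_{\mathcal X}$.*

*Proof.* Use the notation of §2 with $L=\omega_{\mathcal X}$. On surviving components u = d. Going out along a tree, u is nonincreasing by (2.2), while d increases. So a surviving component has no surviving descendant. A surviving outer component therefore contains only one branch at a singular point, and is the closure of a dangling line.

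On a surviving core component, $c_\xi=\rho(\xi)+1$ at the nodes of the core, and $c_\xi=\rho(\xi)=0$ elsewhere. A rational core component contains at least two nodes of the core, so it is not dangling. This proves the first claim.

It also shows that Σ consists of the non-nodal singular points and the dangling components. Assume (S1), so that $A_{2g}$ and $A_{2g+1}$ do not occur. If Z is dangling at p, then p has odd type, its other branch is not dangling, and $H^0(\omega_X|_Z)=\Pi_p$. By (5.1), N generates $\omega_X$ along Σ. So $L_N=\omega_{\mathcal X}$.

Take a basis of N with weights $r_i\ge0$. By Lemma 2.2(1) and (2), it suffices to prove $e\le c\sum r_i$.

Expand a nonzero maximal minor of the surjection in (5.1). This gives disjoint subsets of the basis, one for each p, each mapping to a basis of $\Pi_p$. We can order each subset so that its j-th member has a nonzero coefficient of $x^jdx/y$. Let $r_{p,j}$ be the weight of that member, and put $r(p)=\sum_jr_{p,j}$. We show that p, together with its dangling component if it has one, contributes at most $c\,r(p)$ to e.

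*A non-dangling branch at an $A_{2k+1}$ point.* Here ρ = k and $\varphi_\xi(j)\le r_{p,j}$. The function $\varphi_\xi(a)$ is a nonnegative combination of the functions $(l-a)_+$ for l = 1, …, k. Checking on these functions gives
$$2\int\varphi_\xi\le\frac{2k}{k+1}\sum_{j<k}\varphi_\xi(j)\le\frac{2k}{k+1}\,r(p).$$

*An $A_{2k}$ point.* Here ρ = 2k − 1 and $\varphi_\xi(2j)\le r_{p,j}$. All orders of vanishing below ρ are even. So $\varphi_\xi$ is a nonnegative combination of the $(l-a)_+$ for l = 2, 4, …, 2k−2 and l = 2k−1. Checking on these gives
$$2\int\varphi_\xi\le\frac{(2k-1)^2}{k^2}\,r(p).$$

*A dangling component at an $A_{2k+1}$ point.* Discarding sections can only increase the contribution. So it is at most the Chow weight of the rational normal curve of degree k − 1, with weights $r_{p,j}$. This curve is Chow semistable, so the contribution is at most $\frac{2(k-1)}k\,r(p)$.

The total coefficient of r(p) is therefore
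$$\frac{4k}{k+1},\qquad\frac{(2k-1)^2}{k^2},\qquad\text{or}\qquad\frac{2(2k^2-1)}{k(k+1)}$$
in the odd, even and dangling cases. In each case, the inequality w(p) ≥ 0 says exactly that this coefficient is at most c. ∎

### 5.5 Proof of (b) ⇒ (c)

Suppose that X satisfies (b), hence (S1), but that $X\notin\mathcal A(c)$. Choose a smoothing $\mathcal X$ over ℂ[[t]], and let $N=H^0(\omega_{\mathcal X})$. By Lemma 5.1 and Proposition 4.1, N is semiminimal and
$$F_c(N)=h_c(\mathcal X)>\min F_c.$$

*There are A-models of smaller height arbitrarily close to $\mathcal X$.* Fix c′ ∈ (c,3). By convexity, for each rational ε > 0 there is a lattice $N_1$ with
$$t^\varepsilon N\subset N_1\subset t^{-\varepsilon}N,\qquad F_c(N_1)<F_c(N).$$
Let N′ minimize $F_{c'}$ among the sublattices of $N_1$, and let ℓ be its colength in $N_1$. Then
$$F_c(N')+(c'-c)\ell\ \le\ F_c(N_1)\ <\ F_c(N)\ \le\ F_c(t^\varepsilon N')\ \le\ F_c(N')+cg\varepsilon .$$
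So ℓ ≤ cgε/(c′−c). Hence $t^{\varepsilon'}N\subset N'\subset t^{-\varepsilon'}N$, where ε′ = ε + ℓ tends to 0 with ε.

By Theorem 3.1 for c′, the model $\mathcal X'=\mathcal X_{N'}$ is an A-model. It satisfies
$$h_c(\mathcal X')\le F_c(N')<h_c(\mathcal X),\qquad t^{\varepsilon'}\omega_{\mathcal X}\subset\omega_{\mathcal X'}\subset t^{-\varepsilon'}\omega_{\mathcal X}.$$
A core component survives in its special fibre X′. So X′ has no $A_{2g+1}$ point, by the first part of Lemma 5.1. By (F1), Aut X′ is reductive.

*We may replace $\mathcal X$ by the constant family.* Write $\mathcal A=[I/GL_r]$ as in (F1). The two models give points x(t) and γx(t) of I, where the entries of $\gamma^{\pm1}$ have valuation at least −mε′.

Write a multiple of $\Lambda_c$ as a difference of two linearized line bundles, each embedding I equivariantly in a projective space. In either embedding, let v(t) be a primitive vector representing x(t). Then v(t) − v(0) has valuation at least 1. So for small ε′, the vectors γv(t) and γv(0) have the same valuation and the same projective limit.

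Thus γx(0) is a model of the constant curve X, with special fibre X′. The degree of $\Lambda_c$ on it, relative to the constant model, is $h_c(\mathcal X')-h_c(\mathcal X)<0$.

Consequently, in the total space of a negative multiple of $\Lambda_c$ over $\mathcal A$, a nonzero vector over X specializes to the zero vector over X′. By (F5), this specialization is realized over $[\mathbb A^1/\mathbb G_m]$. The resulting degeneration of X has μ < 0, contradicting (b).

This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

We use α = (11−2c)/(12−c). For a patch H of type n, let $\bar w(H)$ be $w_n$ plus the number of smooth points in ∂H. The *slack* of a collection of disjoint patches is
$$\sum_{p}w(p)-\sum_H\bar w(H),$$
where p runs over the singular boundary points. Condition (S2) says that all slacks are nonnegative.

### The possible values

Let c be critical. Then some curve in $\mathcal A(c)$ satisfies with equality an inequality that is not constant in c. Section 5.2 gives a degeneration with μ = 0 and nonzero λ-weight.

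The central fibre of this degeneration lies in $\mathcal A(c)$, by condition (c). It does not lie in $\mathcal A(c+\varepsilon)$, because its automorphisms act nontrivially on $\Lambda_{c+\varepsilon}$. Condition (S1) only gets weaker as c grows. So this curve has a collection whose slack is zero at c and strictly decreasing.

Assume now that 9/4 < c < 8/3, that is, 17/28 < α < 2/3. By (S1), the singular points are of type $A_1$, $A_2$, $A_3$, $A_4$, or $A_5$ with a dangling line. Their weights are
$$0,\quad c-1,\quad c-2,\quad 4c-9,\quad 3c-7.$$
Two patches can share only nodes and tacnodes. The slack is additive over groups of patches that share only nodes. So we may assume that the collection is connected through tacnodes.

Each patch has $\bar w\ge0$, since otherwise deleting it would make the slack negative. This leaves:

- elliptic tails, with $\bar w=c-1$;
- elliptic bridges, with $\bar w=c-2$;
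- genus 2 tails, with $\bar w=4c-9$ or $3c-7$.

By (S2), an elliptic tail would have to end at a cusp. That forces g = 2, so elliptic tails do not occur.

A cycle of bridges has slack identically 0. So the collection is a chain, and there are three cases.

- **No tail**, with ends p and p′. The slack is w(p) + w(p′) − (c−2). It decreases only if both ends are nodes, and then it vanishes at c = 2.
- **One tail** T, with other end p. The slack is $w(p)-\bar w(T)$. Among the decreasing functions of this form, the zeros in our range are c = 7/3 and c = 5/2.
- **Two tails** T and T′. The slack is $(c-2)-\bar w(T)-\bar w(T')$, which vanishes at c = 16/7, 7/3 or 12/5. The chain is then the whole curve. If it has j bridges, then g = 5 + 2j is odd.

The values c = 16/7, 7/3, 12/5, 5/2 correspond to α = 45/68, 19/29, 31/48, 12/19.

### The values occur

In the table, D is a smooth non-hyperelliptic curve whose genus is chosen to make the total genus g. All other components are smooth. "W" means that the tail is attached at a Weierstrass point, and "non-W" that it is attached at another point.

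| Curve | Slack of the full collection | α |
|---|---|---|
| Two genus 2 tails (W) joined by (g−5)/2 elliptic bridges, all junctions tacnodes | 16 − 7c | 45/68 |
| The same, with both tails non-W | 12 − 5c | 31/48 |
| D with a genus 2 tail (non-W) at a node | 7 − 3c | 19/29 |
| D with a genus 2 tail (non-W) at a tacnode | 5 − 2c | 12/19 |
| D with a hyperelliptic genus 3 tail (W) at a node | 25 − 9c | 49/83 |
| D with a hyperelliptic genus 3 tail (non-W) at a node | 17 − 6c | 32/55 |
| D with a hyperelliptic genus 3 tail (W) at a tacnode | 23 − 8c | 42/73 |
| D joined by two nodes to the ends of a tacnodal chain of m genus 2 curves, each attached at conjugate points | 6m+2 − (2m+1)c | (10m+7)/(18m+10) |

In the last row D has genus g − 3m ≥ 3, and m = 1 gives α = 17/28.

In each curve, every component other than D contains exactly one patch, and there are no other patches. Proper connected subcollections have the following slacks:

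- in the first row, c − 2 or 7 − 3c;
- in the second row, c − 2 or 5 − 2c;
- in the last row, j(6−2c) or j(6−2c) + c − 2, with j ≥ 1.

All of these are positive at the value of c in question, and so is the weight c − 2 of a tacnode. Hence each curve lies in $\mathcal A(c)$ but not in $\mathcal A(c+\varepsilon)$. So c is critical.

At c − ε the hypotheses of (5.3) hold. By (F5), these curves are therefore closed points of $\mathcal A(c-\varepsilon)$. Varying the hyperelliptic components, with D and its attaching points fixed, gives infinitely many points of $\overline M_g(\alpha+\varepsilon)$.

At c, the construction of §5.2 degenerates all these curves, with weight 0, to one and the same curve. In it the patches are replaced by a chain of rational curves with monomial singularities. So these infinitely many points have the same image in $\overline M_g(\alpha)$. ∎
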